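# Three predators on the lattice: the three-dimensional Kreweras walk is not D-finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** The lattice version of the capture problem with three predators is Kreweras' ballot problem with four candidates, also called the 3D Kreweras walk. We prove that neither its excursion numbers nor its survival numbers satisfy a linear recurrence with polynomial coefficients. The model has a finite group, so the planar criterion "D-finite if and only if the group is finite" fails in dimension three. The proof gives complete asymptotic expansions of the Green function and of the Laplace transform of the survival probability. These contain logarithms of every degree, whether or not the Brownian capture exponent is rational.

## 1. Introduction

A prey and three predators move as independent Poisson processes of rate 1, the prey starting one step ahead. Until the capture time $\tau$, the three gaps, each reduced by 1, perform a walk in $\mathbb N^3$ from the origin with steps
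$$(1,1,1),\quad(-1,0,0),\quad(0,-1,0),\quad(0,0,-1).$$
Let $q(i,j,k;n)$ count such walks of length $n$ ending at $(i,j,k)$, and let $Q(x,y,z;t)$ be their generating function. Equivalently, $Q$ counts ballots among four candidates in which the first never trails.

### Previous results

The capture problem is due to Bramson and Griffeath [BG]. Ratzkin and Treibergs [RT] settled the last open case of finiteness of the Brownian mean capture time. They did so by estimating the first Dirichlet eigenvalue $\nu(\nu+1)$ of the spherical triangle $T$ with three angles $2\pi/3$. The same number $\nu=1.8257\ldots$ governs the leading asymptotics of $q$ [DW, BPRT].

With two predators the generating function is algebraic [Kr, BM]. More generally, a small-step quadrant model is D-finite exactly when an associated group is finite (see [BMM, KR, BRS] and the references there). Bostan, Bousquet-Mélou, Kauers and Melczer [BBKM] asked whether this persists in the octant. Bacher, Kauers and Yatchak [BKY] isolated 170 undecided models with finite group. The 3D Kreweras walk, with group $S_4$, is the candidate counterexample singled out in [BPRT].

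Irrationality of $\nu$ would settle the question, but remains open. Dahne and Salvy [DS] computed the eigenvalue to 100 digits, and Biroli [Bi] recently derived a transcendental equation for $\nu$. Hillairet, Jenne and Raschel [HJR] proposed using further terms of the asymptotics, noting that such expansions were not available.

### New results

**Theorem 1.** The sequence $\sum_{i,j,k}q(i,j,k;n)$ is not P-recursive. Neither is $q(i,j,k;n)$, for any fixed $(i,j,k)\in\mathbb N^3$. In particular, $Q$ is not D-finite.

**Corollary.** The multivariate generating function of ballots in which the first candidate never trails is D-finite if and only if there are at most three candidates.

Theorem 1 follows from an asymptotic theorem. For $d=2,3$ put
$$E_d=\Big\{x\in\mathbb R^{d+1}:\sum x_i=0\Big\},\qquad K_d=\{x\in E_d:x_0>x_1,\dots,x_d\}.$$
Let $s_0,\dots,s_d$ be the projections of the standard basis to $E_d$. They generate a lattice. Put $o=s_0$ and $r=|x|$.

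All functions on $K_d$ below are *symmetric*, meaning invariant under permutations of $x_1,\dots,x_d$. A *lattice function* is defined on the lattice points of $\overline{K_d}$ and vanishes on $\partial K_d$. At interior points set
$$\mathcal L_dV(x)=\sum_i\big(V(x-s_i)-V(x)\big).$$
We omit the index when $d=3$. For $\kappa>0$, the bounded solution of $(\kappa-\mathcal L)G_\kappa=\mathbf 1_o$ is
$$G_\kappa(x)=\sum_n\frac{q(x_0-x_1-1,\,x_0-x_2-1,\,x_0-x_3-1;\,n)}{(4+\kappa)^{n+1}}.$$
Its sum is $S_\kappa=\sum_xG_\kappa(x)=\int_0^\infty e^{-\kappa t}\,\mathbb P(\tau>t)\,dt$.

Let $u_1>0,u_2,\dots$ be the orthonormal symmetric Dirichlet eigenfunctions of $T=K\cap\{r=1\}$, with eigenvalues $\nu_j(\nu_j+1)$ in increasing order. Put $\nu=\nu_1$ and $\mu=\nu+\frac12$. In polar coordinates at a vertex of $T$, define $a$ by $u_1\sim a\rho^{3/2}\sin\frac{3\vartheta}2$. Set
$$\gamma=\frac{\pi a^2}{96\sqrt2\,\mu(\mu^2-1)}.$$

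**Theorem 2.** As $\kappa\downarrow0$, both $S_\kappa$ and $G_\kappa(x)$, for each lattice point $x\in K$, have complete asymptotic expansions $\sum_\alpha\kappa^\alpha\Pi_\alpha(\log\kappa)$. The $\Pi_\alpha$ are polynomials, and finitely many exponents $\alpha$ lie below any bound. We have $\gamma>0$, and there are $C(x),C>0$ such that for every $n\ge0$:

1. for $G_\kappa(x)$, the leading term of $\Pi_{\mu+n}(\ell)$ is $-C(x)(\gamma\ell)^n/n!$;
2. for $S_\kappa$, the leading term of $\Pi_{\nu/2-1+n}(\ell)$ is $C(\gamma\ell/2)^n/n!$.

Informally, the lattice replaces $\nu$ by an exponent $\nu+\gamma\kappa+\cdots$ that varies with $\kappa$. We do not decide whether $\nu$ is rational.

### Method

We match expansions near the apex of $K$, near its edges, and in the bulk. In the bulk, $\mathcal L$ is formally conjugate to $\frac12\Delta$. The conjugation leaves a nonzero boundary condition on the edges, which acts like a potential $r^{-4}$.

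That such potentials create logarithms is classical in scattering theory [OSR]. Discrete polyharmonic functions were linked to walk asymptotics in [CFR], and logarithms were found for an infinite-group quadrant model in [ENR]. The matching and compactness arguments adapt standard techniques for elliptic equations on domains with corners.

## 2. The spectrum

**Lemma 3.** We have $\frac32<\nu<2$, $\ \nu_2>\nu+2$ and $a>0$.

*Proof.* The triangle lies strictly inside a lune of angle $2\pi/3$, so $\nu>\frac32$. The test function $\sin\operatorname{dist}(\cdot,\partial T)$ gives $\nu(\nu+1)\le(2\pi+\sqrt3)/(\pi-\sqrt3)$ [RT, §2.2]. Hence $\nu<1.94$ and $(\nu+2)(\nu+3)<19.5$.

The triangle also lies in a cap of radius $\theta_0=\arccos\frac13<1.231$. Symmetric eigenfunctions of the cap have angular frequency divisible by 3. Those of frequency at least 3 have eigenvalue at least 20, by comparison with the hemisphere.

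In Liouville form, the radial operators of the cap and of the flat disc are
$$-\partial_\theta^2-\tfrac14-\tfrac1{4\sin^2\theta}\qquad\text{and}\qquad-\partial_\theta^2-\tfrac1{4\theta^2}.$$
We have $\sin^{-2}\theta\le1+\theta^{-2}$, and the second zero of the Bessel function $J_0$ exceeds $5.52$. So the second radial eigenvalue of the cap is at least $(5.52/\theta_0)^2-\frac12>19.6$. By min–max, $\nu_2>\nu+2$.

Finally, near a vertex, $\int u_1\sin\frac{3\vartheta}2\,d\vartheta$ is a positive bounded solution of a Legendre equation with exponents $\pm\frac32$. Hence $a>0$. ∎

## 3. Continuum problems

Near the edge $x_0=x_1=x_2>x_3$, use the coordinate $z=(x_0+x_1+x_2-3x_3)/\sqrt{12}$ and the projection $y\in E_2$. Let $(\rho,\vartheta)$ be polar coordinates of $y$, with $\vartheta=0$ along $(1,1,-2)$ and $K_2=\{0<\vartheta<2\pi/3\}$. By symmetry it suffices to discuss this edge. Elsewhere, $\rho$ means the distance to the nearest edge.

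Let $\mathbb M=\{\frac32,\frac92,\frac{15}2,\dots\}$. For $n\in\pm\mathbb M$ and $l\in\mathbb N$ put
$$P_{n,l}(y)=\frac{\rho^{n+2l}\sin|n|\vartheta}{2^l\,l!\,(n+1)\cdots(n+l)}.$$
Then $\frac12\Delta P_{n,l}=P_{n,l-1}$, where $P_{n,-1}=0$.

Write $\zeta=\rho e^{i\vartheta}$. The span of the $P_{n,l}$ consists of the real-valued combinations of $\zeta^p\bar\zeta^l$ and $\bar\zeta^p\zeta^l$ ($p\in\frac12+\mathbb Z$, $l\in\mathbb N$) that are odd about $\vartheta=0$ and even about $\vartheta=\pi/3$. It is therefore stable under $S_3$-invariant differential operators with polynomial coefficients.

An *edge expansion* is a formal sum $\sum P_{n,l}(y)f_{n,l}(z)$ with $n$ bounded below. It is *regular* if only $n>0$ occur. Put
$$f^+=(f_{n,0})_{n>0},\qquad f^-=(f_{n,0})_{n<0}.$$
We call $f^-$ the *singular data*. For edge expansions, the equation $(\frac12\Delta-\kappa)\varphi=F$ reads
$$f_{n,l+1}=(\kappa-\tfrac12\partial_z^2)f_{n,l}+F_{n,l}.\tag{1}$$
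Thus $f^\pm$ may be chosen freely and determine the solution.

Let $\mathcal G_M$ be the Fréchet space of 0-homogeneous functions on $K$ with two properties. Away from the edges they have smooth odd extensions across the faces. At an edge they have termwise differentiable expansions $\sum_{n\ge-M,\,l}c_{n,l}P_{n,l}(y/z)$. We use the following vocabulary.

- A *term of degree $c$* is a finite sum $r^c\sum_k(\log r)^kg_k$ with $g_k\in\mathcal G_M$ for some $M$. Its data $f^\pm$ are also said to have degree $c$.
- A *descending series* is a formal sum of terms with degrees tending to $-\infty$. In an *ascending series* the degrees tend to $+\infty$ and $M$ is fixed.
- An *outer function* is a smooth $\mathcal G_M$-valued function of $r>0$. It decreases rapidly at infinity with all derivatives, and has a differentiable expansion at $0$ in an ascending series.

These classes are stable under $S_4$-invariant differential operators with polynomial coefficients. Such operators commute with the formal derivative $D=\partial/\partial(\log r)$. On edge coefficients, $D$ acts as $\partial/\partial(\log z)$.

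We use Kondratiev's theorem [Ko] for the Dirichlet Poisson problem in a plane sector. If the right side has a power expansion at the corner to a given order, a finite-energy solution has an expansion to two orders more, up to an arbitrarily small loss. That expansion consists of termwise particular solutions and homogeneous harmonic functions.

Apply this repeatedly in stereographic coordinates at the vertices, and use reflection at the sides. No logarithms arise, because $\frac12\Delta P_{n,l+1}=P_{n,l}$. It follows that the regular elements of $\mathcal G_M$ form the common domain of all powers of the Dirichlet Laplacian $\Delta_T$. They are thus the sums $\sum c_ju_j$ with $c_j$ rapidly decreasing. The topologies agree by the closed graph theorem.

Separating variables in $\frac12\Delta w=w$ gives the ascending Bessel series
$$I_j^+=r^{\nu_j}(1+\cdots)u_j,\qquad I_j^-=r^{-\nu_j-1}(1+\cdots)u_j,$$
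whose degrees increase in steps of 2. They contain no logarithms, except that $DI_j^-$ is a multiple of $I_j^+$ when $\nu_j\in\frac12+\mathbb Z$. Projection on the $u_j$ shows:

> **(R)** An ascending solution of $\frac12\Delta w=w$ with no singular data in degrees $\le c$ agrees, up to degree $c$, with a combination of the $I_j^\pm$.

**Lemma 4.**

(a) Given a term $F$ of degree $c-2$ and singular data of degree $c$, there is a term $\varphi$ of degree $c$ with those data and $\frac12\Delta\varphi=F$.

(b) Let $w$ be an ascending solution of $\frac12\Delta w=w$. Let $f^-$ be smooth data, rapidly decreasing with all derivatives, with differentiable expansion $f^-(w)$ at $z=0$. Then $\frac12\Delta\varphi=\varphi$ has an outer solution with singular data $f^-$ and an expansion $w+\sum_jc_jI_j^+$.

*Proof.* (a) By (1) and Borel's lemma, we may assume that the data vanish and that $F$ vanishes to infinite order at the edges. With $\varphi=r^cg$, the equation becomes
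$$\big(\Delta_T+(c+D)(c+1+D)\big)g=2r^{2-c}F.$$
Off the kernel of $\Delta_T+c(c+1)$, solve by a finite Neumann series in $D$. On that finite-dimensional kernel, the operator is a nonzero polynomial in $D$, hence surjective on polynomials in $\log r$.

(b) Apply Borel's lemma at $r=0$, and then at the edges using (1). It remains to solve $(\frac12\Delta-1)\varphi=F$, where $F$ is an outer function vanishing to infinite order at the apex and the edges.

Take the finite-energy solution $\sum\varphi_j(r)u_j$. By variation of constants, each summand decreases rapidly at infinity and is asymptotic at $0$ to a multiple of $I_j^+$. When $\nu_j>N+1$, both $r^N$ and $r^{-N}$ are strict supersolutions of the radial equation. For these $j$ we get $\varphi_j=O(j^{-\infty})\min(r^N,r^{-N})$. The equation then bounds the derivatives. As $N$ is arbitrary, the claim follows. ∎

## 4. Two lattice tools

In this section $d=2$ or $3$. For $d=2$ the exponents $\nu_j$ run through $\mathbb M$.

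### Conjugation to the Laplacian

The symbol of $\mathcal L_d$ on $E_d$ is $\sigma(\xi)=\sum(e^{-\xi_i}-1)=\frac12|\xi|^2+\cdots$. There is an $S_{d+1}$-equivariant formal map $\psi=\mathrm{id}+\psi^{(2)}+\psi^{(3)}+\cdots$ with $\sigma(\psi(\eta))=\frac12|\eta|^2$. Indeed, an invariant error $p$ of degree $k\geq3$ is removed by adding $-\nabla p/k$ to $\psi$. For $d=3$, with $p_k=\sum\eta_i^k$, this gives
$$\psi_i=\eta_i+\tfrac16\big(\eta_i^2-\tfrac14p_2\big)+\tfrac1{36}\big(\eta_i^3-\tfrac14p_3\big)-\tfrac5{288}p_2\eta_i+\cdots.\tag{2}$$

In multi-index notation, define
$$J=\sum_\alpha\frac{x^\alpha(\psi(\partial)-\partial)^\alpha}{\alpha!}=1+J_1+J_2+\cdots.$$
The invariant operator $J_k$ lowers degrees by $k$ and has order at most $2k$. The same holds for the components of $J^{-1}$. Since $Je^{\eta\cdot x}=e^{\psi(\eta)\cdot x}$, we have the formal identity
$$\mathcal L_dJ=J\cdot\tfrac12\Delta.\tag{3}$$

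### The Poisson equation

For $-1\le c<\nu_1$ there is a barrier $W_c\asymp(1+r)^c$ on $\overline{K_d}$ with $-\mathcal L_dW_c\gtrsim(1+r)^{c-2}$. To build it, multiply $r^c$ by the ground state of a slightly larger spherical domain, and evaluate at $x+Mo$ with $M$ large. Taylor's formula gives the inequality.

**Lemma 5.** Put $\nu_j'=\nu_j+d-2$. Suppose there are lattice functions $\Psi_j=r^{-\nu_j'}(u_j+o(1))$ with $\mathcal L_d\Psi_j=O(r^{-\infty})$. Then for each $f=O(r^{-\infty})$, the equation $\mathcal L_dV=f$ has a solution with an asymptotic expansion $V\sim\sum b_jΨ_j$.

*Proof.* Exhaustion and the barrier $W_{-1}$ give a solution $V=O(r^{-1})$. Fix $\nu_n'<N<\nu_{n+1}'$. Let
$$m(R)=\min_{\Psi\in\operatorname{span}(\Psi_1,\dots,\Psi_n)}\ \sup_{r\ge R}|V-\Psi|,$$
attained at $\Psi^R$. For large $R$, linear independence of the leading terms gives
$$\sup_{r\ge R}\Big|\sum_{j\le n}b_j\Psi_j\Big|\asymp\max_j|b_j|R^{-\nu_j'}.\tag{4}$$
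We claim that, for a suitable fixed $M$ and all large $R$,
$$m(MR)\le M^{-N}m(R)+R^{-2N}.\tag{5}$$

Suppose this fails along a sequence of $R$. Then $m(R)\ge R^{-2N}$. On $r\ge R$, the function $U=(V-\Psi^R)/m(R)$ satisfies $|U|\le1$ and $\mathcal L_dU=O(r^{-\infty})$, uniformly in $R$.

The functions $U(R\,\cdot)$ are asymptotically equicontinuous on compact subsets of $\overline{K_d}\cap\{r>1\}$. This follows by optional stopping for the walk with generator $\mathcal L_d$. In the interior, two walks started $\eta R$ apart can be coupled, one Poisson coordinate at a time, before travelling a fixed fraction of $R$, with probability tending to 1 as $\eta\to0$. Near a face, use gambler's ruin.

A subsequence therefore converges to a bounded harmonic function on $K_d\cap\{r>1\}$ that vanishes on the faces. Write it as $\sum b_jr^{-\nu_j'}u_j$. For $r\ge2$, its part with $j>n$ is at most $Cr^{-\nu_{n+1}'}$, with $C$ depending only on $n$.

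Subtract $\sum_{j\le n}b_jR^{\nu_j'}\Psi_j$ from $U$, and apply the maximum principle on $r\ge MR$, using $W_{-1}$ to absorb the source. This gives
$$m(MR)\le\big(CM^{-\nu_{n+1}'}+o(1)\big)m(R),$$
a contradiction if $M$ is large. So (5) holds.

Iterating (5) gives $m(R)=O(R^{-N})$. By (4), the $j$th coefficients of $\Psi^R$ and $\Psi^{MR}$ differ by $O(R^{\nu_j'-N})$. Summing these differences gives $V=\sum_{j\le n}b_j\Psi_j+O(r^{-N})$. ∎

Take $d=2$. By (3), lattice functions asymptotic to $JP_{-m,0}$, $m\in\mathbb M$, satisfy the hypothesis of Lemma 5. Induction on $l$ now gives lattice functions $H_{m,l}$ on $K_2$ with
$$\mathcal L_2H_{m,l}=H_{m,l-1},\qquad H_{m,-1}=0,\qquad H_{m,l}\sim\widetilde H_{m,l}=J(P_{m,l}+\cdots).$$
The dots denote a descending series in the $P_{-m',l'}$ with $m'\in\mathbb M$ and $l'\le l$. At each step, raise the second indices in the previous series by one, take an asymptotic sum, and correct it by Lemma 5.

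## 5. The edge condition

From now on $d=3$. With $h=1/\sqrt{12}$, we have exactly
$$\mathcal L-\kappa=e^{-h\partial_z}(\mathcal L_2-\Lambda),\qquad\Lambda=(\kappa+4)e^{h\partial_z}-e^{4h\partial_z}-3=\kappa-\tfrac12\partial_z^2+\cdots.$$
Expand $\Lambda$ in powers of $\partial_z$. For any functions $g=(g_m(z))_{m\in\mathbb M}$, the series
$$\mathcal Eg=\sum_{m,l}H_{m,l}(y)\,\Lambda^lg_m(z)$$
formally solves the lattice equation near the edge. Define $\widetilde{\mathcal E}g$ by replacing $H$ with $\widetilde H$.

Give $x$ weight $1$, $\kappa$ weight $-2$, and $g_m$ weight $-m$. In the part of $\widetilde{\mathcal E}g$ of weight $-k$, the function $g_m$ occurs only with powers $\rho^j$ where $j\ge m-k$. In $J^{-1}\widetilde{\mathcal E}g$ the corresponding bound is $j\ge m-2k$.

By (3), $J^{-1}\widetilde{\mathcal E}g$ solves $\frac12\Delta\varphi=\kappa\varphi$. Write its data as $f^+=Ag$ and $f^-=A'g$. At top weight, $A$ is the identity and $A'$ is zero. We can therefore form
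$$B=A'A^{-1}=\sum_{k\ge1}B_k,$$
where $B_k$ lowers weight by $k$. Its entries are polynomials in $z,\partial_z,\kappa$. The $(n,m)$ entry vanishes unless $n\ge m-2k$.

A formal sum $\varphi$ of solutions of $\frac12\Delta\varphi=\kappa\varphi$, with weights tending to $-\infty$, is *admissible* if
$$f^-(\varphi)=Bf^+(\varphi).$$
Its *bulk series* is $J\varphi$. Its *edge series* is $\mathcal Eg$, where $g=A^{-1}f^+(\varphi)$. Both formally solve the lattice equation. By (1), both re-expand to $\widetilde{\mathcal E}g$.

The next computation is the source of the logarithms in Theorem 2.

**Lemma 6.** We have $B_1=0$. The only nonzero entry of $B_2$ is the $(-\frac32,\frac32)$ entry, which is multiplication by $\beta z$, where $\beta=1/(144\sqrt2)$.

*Proof.* The vanishing statements follow from $n\ge m-2k$. Write $J^{-1}\widetilde{\mathcal E}g=\varphi_0+\varphi_1+\varphi_2+\cdots$ by weight. Then $\varphi_0$ and $\varphi_1$ are regular. The weight $-2$ part of $\widetilde{\mathcal E}g$ is
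$$\varphi_2+J_1\varphi_1+J_2\varphi_0,$$
and it contains no power of $\rho$ below $-\frac12$. Here
$$J_1=x\cdot\psi^{(2)}(\partial),\qquad J_2=x\cdot\psi^{(3)}(\partial)+\tfrac12\sum x_ix_j\psi_i^{(2)}(\partial)\psi_j^{(2)}(\partial).$$

By $S_3$-invariance, the $z$-component $\psi_z^{(2)}(\partial)$ is a combination of $\Delta_y$ and $\partial_z^2$, so it preserves regular expansions. A factor $y\cdot\psi_y^{(2)}(\partial)$ lowers the power of $\rho$ by at most 1. The factor $y\cdot\psi_y^{(3)}(\partial)$ lowers it by at most 2. Hence $\rho^{-3/2}$ arises in $J_1\varphi_1+J_2\varphi_0$ only from the part of $z\psi_z^{(3)}(\partial)$ that is cubic in $\partial_y$.

Since $\psi_z=-\frac2{\sqrt3}\psi_3$, formula (2) shows that this part is
$$\frac z{72\sqrt3}\,p_3(\partial_y),\qquad\text{where}\quad p_3(\partial_y)=-\frac4{\sqrt6}\big(\partial_\zeta^3+\partial_{\bar\zeta}^3\big).$$
It sends $P_{3/2,0}=\operatorname{Im}\zeta^{3/2}$ to $-\beta zP_{-3/2,0}$. This contribution must be cancelled by $\varphi_2$. ∎

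## 6. Solutions near the apex

Let $\varphi=\sum_l\kappa^l\varphi^l$ be admissible, where each $\varphi^l$ is a descending series of degree at most $c_0+2l$. Fix $l$, put $c=c_0+2l$, and take the coefficients of $\kappa^l$ in the bulk and edge series.

The edge terms are $H_{m,l'}(y)z^{c'}\log^kz$ with $m+2l'+c'\le c$. So the common re-expansion contains only powers $\rho^jz^{c'}$ with $j+c'\le c$ and $c'\le c-\frac32$. Up to logarithms, it follows that:

- a bulk term of degree $c-k$ is $O\big(r^c\rho^{-k}(\rho/r)^{3/2}\big)$;
- an edge term is $O\big(r^c(\rho/r)^{c-c'}\big)$.

Thus, as $r\to\infty$, the bulk series is an asymptotic series in $\rho\ge r^{1/4}$, and the edge series is one in $\rho\le r^{3/4}$. On the overlap both are asymptotic to their common re-expansion.

By Borel summation there is a lattice function $V^l$ with both expansions. We say that $V^l$ *realizes* $\varphi^l$. Taylor's formula gives $\mathcal LV^l-V^{l-1}=O(r^{-\infty})$, where $V^{-1}=0$. This step needs the equation and admissibility only modulo $\kappa^{l+1}$.

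Put
$$\varepsilon=\sqrt\kappa,\qquad L=\log\varepsilon,\qquad\nu_0=-\nu-1.$$
Let $\Gamma$ be the additive monoid generated by $2$, $3$, $2\nu+1$ and the $\nu_i-\nu$ for $i\ge2$. It has finitely many elements below any bound. By Lemma 3, its noninteger elements are at least
$$\omega_*:=\min(\nu_2-\nu,\ 2\nu-1)>2.$$

**Proposition 7.** There are formal series $V_j=\sum_l\kappa^lV_j^l$ of lattice functions with $(\kappa-\mathcal L)V_0=\mathbf 1_o$ and $(\kappa-\mathcal L)V_j=0$ for $j\ge1$. They realize admissible series $\phi_j$ of the form
$$\varepsilon^{\nu_j}\phi_j(x)=\sum_{\delta\in\Gamma}\varepsilon^\delta\,(e^{-LD}w_{j,\delta})(\varepsilon x).\tag{6}$$
Here $w_{j,\delta}$ is an ascending solution of $\frac12\Delta w=w$ with degrees in $\nu_j-\delta+2\mathbb N$. Moreover, $w_{j,0}=I_j^+$ for $j\ge1$, and $w_{0,0}=bI_1^-$ with $b>0$. Finally, $V_1^0>0$ in $K$.

*Proof.* Admissibility prescribes the singular data of each term from terms of higher weight. So Lemma 4(a) extends $r^{-\nu_i-1}u_i$, $i\ge1$, to a descending harmonic series that is admissible modulo $\kappa$. Its realization $\Psi_i$ satisfies the hypothesis of Lemma 5.

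Let $V_0^0\sim\sum b_i\Psi_i$ solve $\mathcal LV_0^0=-\mathbf 1_o$. It is nonnegative by the maximum principle. It is not $O(r^{-\infty})$. Indeed, let $p$ be the product of the three gaps $x_0-x_i$. The adjoint operator satisfies $\mathcal L^*p=1+\sum_i(x_0-x_i)>0$, whereas rapid decay would give $\sum V_0^0\mathcal L^*p=-p(o)<0$. So the leading angular term of $V_0^0$ is a nonzero nonnegative eigenfunction. Hence $b:=b_1>0$.

Construct the remaining coefficients by induction on $l$. The top term of $\phi_j^l$ is the term of degree $\nu_j+2l$ in $I_j^+$, or in $bI_1^-$ if $j=0$. Lemma 4(a) supplies the lower terms; take zero whenever both the right side and the data vanish. Realize this series, and use Lemma 5 to make $\mathcal LV_j^l=V_j^{l-1}$ exact. The correction adds a series in the $\Psi_i$, which preserves admissibility modulo $\kappa^{l+1}$.

Since $B_1=0$, all degrees have the form $\nu_j+2l-\delta$ with $\delta\in\Gamma$. Collecting terms with equal $\delta$ gives (6).

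The bounds above give $V_1^0=r^\nu u_1+O(r^{\nu-1/4})$. Apply the minimum principle to $V_1^0+\eta W_c$ with $\nu-\frac14<c<\nu$, and let $\eta\downarrow0$. This gives $V_1^0\ge0$. Irreducibility of the walk in $K$ makes the inequality strict. ∎

## 7. The logarithms

Admissibility of $\phi_j$ means that, with $\kappa=1$ in $B_i$,
$$f^-(w_{j,\delta})=\sum_{i\ge2}B_if^+(w_{j,\delta-i}).\tag{7}$$
The operator $B_i$ commutes with $D$, changes degrees by integers, and lowers them by at most $i$. Define
$$\omega(c)=\begin{cases}0,&c\in-\nu+\mathbb Z,\\ \min\big(\omega_*,\max(\nu-c,0)\big),&\text{otherwise.}\end{cases}$$
On each class modulo $\mathbb Z$, this function is nonincreasing and 1-Lipschitz.

**Lemma 8.** If $r^c\log^kr$ occurs in $w_{j,\delta}$, then $2k\le\delta-\omega(c)$.

*Proof.* First, every term of degree $c$ satisfies $\delta\ge\omega(c)$. For $j\ge1$ this holds because $c\ge\nu-\delta$. For $j=0$ it holds because $c\notin-\nu+\mathbb Z$ forces $\delta\notin\mathbb Z$. This covers $k=0$.

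We now induct on $\delta$. Let $w$ be the part of $w_{j,\delta}$ in one class of degrees modulo $\mathbb Z$. Suppose its singular data of degree $c'$ contain $\log^{k'}z$. By (7) and induction, $2k'\le\delta-i-\omega(c'+i)$ for some $i\ge2$. Hence
$$2k'\le\delta-\max(2,\omega(c')).$$
Outside the class $-\nu+\mathbb Z$, we also get $2k'\le\delta-2-\omega_*$ when $c'\le-\nu-1$, because $2\nu+1\ge2+\omega_*$.

Let $k\ge1$ and $2k>\delta-\omega(c)$. We show that $D^kw$ has no term of degree $c$.

In the class $-\nu+\mathbb Z$, the series $D^{k-1}w$ has no singular data. By (R) it has no logarithms, since $\nu\notin\frac12+\mathbb Z$. In any other class there are three cases.

1. Suppose $c\le-\nu-1$. Then $D^{k-1}w$ has no singular data up to degree $c$. By (R) it has no logarithms there.
2. Suppose $-\nu-1<c<\nu$. Then $D^kw$ has no singular data up to degree $c$. By case 1 it has no terms of degree $\le-\nu-1$. By (R) it vanishes up to degree $c$.
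3. Suppose $c\ge\nu$. Then $D^{k-1}w$ has no singular data. Also $2(k-1)>\delta-\omega_*$, so by case 1 or the first paragraph it has no terms of degree $\le-\nu-1$. It is therefore a combination of the $I_i^+$, and has no logarithms. ∎

Let $\mathcal Z$ be the space of formal combinations of the $I_i^+$ with $i\ge2$.

**Lemma 9.** Modulo $\mathcal Z$, for every $n\ge0$,
$$D^nw_{0,2n}\equiv b(-\gamma)^nI_1^-,\qquad D^nw_{1,2n}\equiv\gamma^nI_1^+,\qquad D^nw_{j,2n}\equiv0\quad(j\ge2).$$

*Proof.* Suppose $v=D^nw_{j,2n}\equiv c_+I_1^++c_-I_1^-$, and put $w=D^nw_{j,2n+2}$. We must show that $Dw\equiv\gamma(c_+I_1^+-c_-I_1^-)$.

By (7) and Lemma 8, $f^-(w)=B_2f^+(v)$, and $Dw$ has neither singular data nor logarithms. The singular data of $w$ have degrees at least $-\nu-3>-\nu_2-1$. By (R), $Dw$ therefore contains no $I_i^-$ with $i\ge2$.

Write $I_1^\pm=Y_\pm(r)u_1$, and let $Y(r)=\int_Tw(r\,\cdot)\,u_1$. Suppose the only singular coefficient $c_{n,0}$ of $g\in\mathcal G_M$ is $c_{-3/2,0}=s$, and no smaller $n$ occurs. Green's formula on $T$ with three small sectors removed gives
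$$\int_T(u_1\Delta_Tg-g\Delta_Tu_1)=3\cdot3as\int_0^{2\pi/3}\sin^2\tfrac{3\vartheta}2\,d\vartheta=3\pi as.$$

By Lemma 6, the value of $s$ for $w(r\,\cdot)$ is $\beta ar^{-2}(c_+Y_++c_-Y_-)$, plus terms of degree at least $\nu_2-2>\nu$. Put $\Theta=r\partial_r+\frac12$ and $\gamma_0=3\pi\beta a^2$. Up to degree $\nu$ we obtain
$$(\Theta^2-\mu^2-2r^2)Y=-\gamma_0r^{-2}(c_+Y_++c_-Y_-).$$

Treat the two signs separately, with $m=\pm\mu$. We have $Y_\pm=r^{m-1/2}\big(1+\frac{r^2}{2m+2}+\cdots\big)$. A particular solution is
$$c_\pm r^{m-1/2}\big(y_0r^{-2}+y_1\log r+\cdots\big),$$
where
$$(4-4m)y_0=-\gamma_0,\qquad 2my_1-2y_0=-\frac{\gamma_0}{2m+2}.$$
Therefore
$$y_1=\frac{\gamma_0}{2m(m^2-1)}=\pm\gamma.$$
The homogeneous solutions $Y_\pm$ have no logarithms, so this determines $Dw$ modulo $\mathcal Z$. ∎

## 8. Proof of Theorem 2 for the Green function

### Matching

We seek an *inner series*
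$$\mathcal V=V_0+\sum_{j\ge1}\sum_{\delta\in\Gamma}\varepsilon^{\nu+1+\delta+\nu_j}c_{j,\delta}(L)\,V_j\tag{8}$$
and an admissible series
$$\varphi=\sum_{\delta\in\Gamma}\varepsilon^{\nu+1+\delta}\varphi_\delta(\varepsilon x).$$
Here the $c_{j,\delta}$ are polynomials, and each $\varphi_\delta$ is a polynomial in $L$ whose coefficients are outer solutions. In view of (6), we require that, as $r\to0$,
$$\varphi_\delta\sim e^{-LD}w_{0,\delta}+\sum_{j\ge1}\ \sum_{\delta'+\delta''=\delta}c_{j,\delta'}(L)\,e^{-LD}w_{j,\delta''}.\tag{9}$$
The right side is an ascending series, since $\nu_j\to\infty$.

Proceed by induction on $\delta$. The data $f^-(\varphi_\delta)=\sum_iB_if^+(\varphi_{\delta-i})$ are already known. By (7), they are compatible with (9). The only unknown part of (9) is $\sum_jc_{j,\delta}I_j^+$. So Lemma 4(b), applied to each power of $L$, produces $\varphi_\delta$ and the $c_{j,\delta}$. By Lemma 8 and induction, their degrees in $L$ are at most $\delta/2$.

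### Error estimate

We now have three series: the inner series (8), and the edge and bulk series of $\varphi$. Apart from powers of $L$, their terms have the forms below.

| Series | Term | Small quantity |
|---|---|---|
| inner | $\varepsilon^nV(x)$, with $V$ of degree at most $n$ | $q_1=\varepsilon r$ |
| edge | $\varepsilon^nH_{m,l}(y)g(\varepsilon z)$, with $n\ge m+2l$ | $q_2=\rho/r$ |
| bulk | $\varepsilon^n\Phi(\varepsilon x)$, with $\Phi$ an outer function | $q_3=1/\rho$ |

In each series $n\ge0$, and finitely many terms have $n$ below any bound.

Each pair of series has the same re-expansion. For edge and bulk this is admissibility. For inner and bulk it follows by applying $J$ to (9). For inner and edge it follows by applying $\mathcal EA^{-1}f^+$ to (9).

A monomial $\varepsilon^\alpha z^c\rho^j$ in the full re-expansion has size
$$q_1^{\alpha}\,q_2^{\alpha-c}\,q_3^{\alpha-c-j}.$$
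These three exponents are its values of $n$ in the three series, so all are nonnegative. This bounds the singularities of $g$ and $\Phi$ at the apex and the edges. Consequently, a term of the $i$th series is $O(q_i^n)$ up to logarithms. Edge and bulk terms also decrease rapidly in $\varepsilon r$. A derivative of a bulk term gains a factor $1/\rho$, and a $z$-derivative of an edge term gains $1/z$.

Truncate all three series at $n\le n_0$, and put $Z_i=\{q_i\le\varepsilon^{1/4}\}$. Given $N$, the following hold for large $n_0$, with errors $O(\varepsilon^N(1+\varepsilon r)^{-4})$.

- On $Z_i$, the $i$th truncation solves $(\kappa-\mathcal L)U=\mathbf 1_o$. This follows from its formal equation and Taylor's formula.
- On $Z_i\cap Z_{i'}$, the two truncations agree. Each differs from their common double expansion, truncated in both orders, by $O(q_i^{n_0}+q_{i'}^{n_0})$ up to logarithms. The expansions of Section 6 apply here, because $\rho\ge r^{1/3}$ on $Z_1\cap Z_3$ and $\rho\le r^{2/3}$ on $Z_1\cap Z_2$.

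Since $q_1q_2q_3=\varepsilon$, the smallest $q_i$ is at most $\varepsilon^{1/3}$. At each interior lattice point, define $U$ by the truncation with smallest $q_i$, and set $U=0$ on the boundary. The point and all its interior neighbours lie in that $Z_i$. Hence
$$(\kappa-\mathcal L)U-\mathbf 1_o=O\big(\varepsilon^N(1+\varepsilon r)^{-4}\big).$$
The resolvent has norm at most $1/\kappa$ on $\ell^1$. Therefore
$$\|G_\kappa-U\|_{\ell^1}=O(\varepsilon^{N-5}).\tag{10}$$
In particular, for fixed $x$, the series (8) is a complete asymptotic expansion of $G_\kappa(x)$.

### The top logarithms

Let $\Phi_n$ be the coefficient of $L^n$ in $\varphi_{2n}$. It has no singular data, because all earlier $\varphi_\delta$ have degree less than $n$ in $L$. Put $c(s)=\sum_ns^n[L^n]c_{1,2n}$. By (9) and Lemmas 8 and 9,
$$\sum_ns^n\Phi_n\sim be^{\gamma s}I_1^-+c(s)e^{-\gamma s}I_1^+\pmod{\mathcal Z}.$$

The components of $\Phi_n$ along $u_j$, $j\ge2$, solve a modified Bessel equation and vanish at both ends. They are therefore zero. The component along $u_1$ is a multiple of $r^{-1/2}K_\mu(\sqrt2\,r)u_1$, where $K_\mu$ is the Macdonald function. Normalize this positive solution as
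$$\mathcal K=I_1^--C_\mu I_1^+,\qquad C_\mu=2^{-\mu}\frac{\Gamma(1-\mu)}{\Gamma(1+\mu)}.$$
Here $C_\mu>0$ because $2<\mu<3$. We conclude that
$$\Phi_n=\frac{b\gamma^n}{n!}\,\mathcal K,\qquad c(s)=-bC_\mu e^{2\gamma s}.\tag{11}$$

Consider the coefficient of $\varepsilon^{2\mu+2n}$ in (8). The series $V_0$ does not contribute, since $\mu\notin\mathbb Z$. The term $c_{j,\delta}V_j^l$ contributes when $\nu_j-\nu+\delta+2l=2n$. Its degree in $L$ is less than $n$ unless $j=1$ and $l=0$. So the leading term is
$$-bC_\mu V_1^0(x)\,\frac{(2\gamma L)^n}{n!}.$$
Since $2L=\log\kappa$ and $V_1^0(x)>0$, this proves part 1. ∎

## 9. Proof of Theorem 2 for the capture time

By (10), it suffices to sum $U$ over the lattice. Call $\alpha-2k$ the *defect* of the monomial $\varepsilon^\alpha L^k$. We show that all monomials of $S_\kappa$ have defect at least $\nu-2$, and identify those for which equality holds.

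Inner monomials have defect at least $0$. Write the bulk terms as $\varepsilon^{\nu+1+\delta}L^k\Phi(\varepsilon x)$, where now $\delta\in\Gamma+\mathbb N$. They satisfy $2k\le\delta$, with equality only for the functions $\Phi_n$. If the expansion of $\Phi$ at $0$ contains $r^c\log^{k'}r$, then (9) and Lemma 8 give
$$2(k+k')\le\delta-\omega(c).\tag{12}$$
Here we used that $J_i$ raises $\delta$ by $i$ and lowers $c$ by $i$. Similarly, in an edge term $\varepsilon^nL^kH(y)g(\varepsilon z)$, we have $n\ge\nu+\frac52+2(k+k')$, where $k'\geq 0$ is the logarithmic degree of $g$ at $0$.

Fix $\varepsilon_0$, and let $\varepsilon\in[\varepsilon_0/4,\varepsilon_0]$. Split the sum by smooth cutoffs at $r\asymp R=\varepsilon_0^{-2/3}$ and at $\rho\asymp R'=\varepsilon_0^{-1/3}$. Choose the first cutoff to depend only on $z$ near an edge. The three pieces lie in $Z_1$, $Z_2$ and $Z_3$. Coefficients below may depend on $\varepsilon_0$.

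**Inner piece.** This is a linear combination of inner monomials.

**Edge piece.** For fixed $y$, Poisson summation replaces the sum over $z$ by an integral, with error $O(\varepsilon^\infty)$. Subtract the expansion of $g$ at $0$ and integrate it termwise. This yields inner monomials, and monomials $\varepsilon^{n-1}L^{k''}$ with $k''\le k+k'+1$. The latter have defect at least $\nu-\frac12$.

**Bulk piece.** The summand is smooth, and vanishes on the faces and near the edges. Apply Euler–Maclaurin in the gap coordinates. To any prescribed order, the sum is a positive constant times the integral over $K$, plus face integrals of derivatives of order $i\ge1$.

In each integral, subtract finitely many terms of the apex expansion, then of the edge expansion, and integrate these explicitly. The cutoffs can be removed from the remainder with arbitrarily small error. The lower limits $R$ and $R'$ contribute monomials of the two kinds already found. Integration in $\rho$ creates no logarithm, because all its exponents lie in $\frac12+\mathbb Z$.

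What remains are the finite-part integrals. They have order $\varepsilon^{\nu-2+\delta}L^k$ for the integral over $K$, and $\varepsilon^{\nu-1+i+\delta}L^k$ for a face. An additional logarithm occurs only for an apex term of critical degree, which is $c=-3$ for $K$ and $c=i-2$ for a face. By (12), these critical contributions have defects at least
$$\nu-4+\omega(-3)\qquad\text{and}\qquad\nu-3+i+\omega(i-2).$$
Both exceed $\nu-2$, since $\omega(-3)=\omega_*>2$ and $\omega(-1)>0$.

So defect $\nu-2$ is attained only by the integrals of the $\Phi_n$ over $K$. These converge because $\nu<2$. By (11), they contribute a fixed positive multiple of
$$\varepsilon^{\nu-2+2n}\frac{(\gamma L)^n}{n!}\int_K\mathcal K.$$

It remains to remove the dependence on $\varepsilon_0$. For given $N$, we have approximated $S_\kappa$ to within $O(\varepsilon_0^N)$ on each interval $[\varepsilon_0/4,\varepsilon_0]$, using one fixed finite set of monomials. Compare $\varepsilon_0$ with $\varepsilon_0/2$ on the overlap. By linear independence, the coefficients of $\varepsilon^\alpha L^k$ differ by $O(\varepsilon_0^{N-\alpha}|\log\varepsilon_0|^C)$. Summing over dyadic scales gives a fixed expansion with error $O(\varepsilon^{N-1})$. This proves part 2. ∎

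## 10. Proof of Theorem 1 and the corollary

Let $F(\kappa)$ be $G_\kappa(x)$ or $S_\kappa$. Since there are at most $4^n$ walks of length $n$, we have $|F^{(k)}(\kappa)|\le k!\,\kappa^{-k-1}$. Landau's interpolation inequality on dyadic intervals then shows that the expansion of $F$ can be differentiated termwise.

Suppose the corresponding sequence is P-recursive. Then $F$ satisfies a linear differential equation with polynomial coefficients. Write it as a finite sum
$$R_0(\kappa\partial_\kappa)F=\sum_{i\ge1}\kappa^iR_i(\kappa\partial_\kappa)F,$$
with polynomials $R_i$ and $R_0\ne0$. Substituting the expansion gives
$$R_0(\alpha+\partial_\ell)\Pi_\alpha=\sum_{i\ge1}R_i(\alpha-i+\partial_\ell)\Pi_{\alpha-i}.$$
So $\deg\Pi_\alpha$ can exceed the largest earlier degree only by the multiplicity of $\alpha$ as a root of $R_0$. Hence $\deg\Pi_\alpha\le\deg R_0$ for all $\alpha$. This contradicts Theorem 2.

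Specializations of D-finite series are D-finite [Li], so $Q$ is not D-finite. This proves Theorem 1.

For the corollary, mark each candidate's votes by a separate variable. With at least four candidates, setting the first four variables to $t$ and the rest to $0$ gives $Q(1,1,1;t)$, which is not D-finite. With at most three candidates, the series is algebraic [BM]. ∎

## References

- [BKY] A. Bacher, M. Kauers, R. Yatchak, *Continued classification of 3D lattice models in the positive octant*, FPSAC 2016; arXiv:1511.05763.
- [Bi] M. Biroli, *Capture of a diffusing lamb by three diffusing lions: hidden symmetry and an exact solution*, arXiv:2611.35079.
- [BPRT] B. Bogosel, V. Perrollaz, K. Raschel, A. Trotignon, *3D positive lattice walks and spherical triangles*, arXiv:1804.06245.
- [BBKM] A. Bostan, M. Bousquet-Mélou, M. Kauers, S. Melczer, *On 3-dimensional lattice walks confined to the positive octant*, arXiv:1409.3669.
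- [BRS] A. Bostan, K. Raschel, B. Salvy, *Non-D-finite excursions in the quarter plane*, J. Combin. Theory Ser. A 121 (2014).
- [BM] M. Bousquet-Mélou, *Walks in the quarter plane: Kreweras' algebraic model*, Ann. Appl. Probab. 15 (2005).
- [BMM] M. Bousquet-Mélou, M. Mishna, *Walks with small steps in the quarter plane*, Contemp. Math. 520 (2010).
- [BG] M. Bramson, D. Griffeath, *Capture problems for coupled random walks*, in Random Walks, Brownian Motion and Interacting Particle Systems, Birkhäuser, 1991.
- [CFR] F. Chapon, É. Fusy, K. Raschel, *Polyharmonic functions and random processes in cones*, arXiv:2001.07149.
- [DS] J. Dahne, B. Salvy, *Computation of tight enclosures for Laplacian eigenvalues*, arXiv:2003.08095.
- [DW] D. Denisov, V. Wachtel, *Random walks in cones*, Ann. Probab. 43 (2015).
- [ENR] A. Elvey Price, A. Nessmann, K. Raschel, *Logarithmic terms in discrete heat kernel expansions in the quadrant*, arXiv:2309.15209.
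- [HJR] L. Hillairet, H. Jenne, K. Raschel, *Lattice walks confined to an octant in dimension 3: (non-)rationality of the second critical exponent*, Ann. Inst. H. Poincaré D 11 (2024).
- [Ko] V. A. Kondratiev, *Boundary value problems for elliptic equations in domains with conical or angular points*, Trudy Moskov. Mat. Obshch. 16 (1967).
- [Kr] G. Kreweras, *Sur une classe de problèmes de dénombrement liés au treillis des partitions des entiers*, Cahiers du B.U.R.O. 6 (1965).
- [KR] I. Kurkova, K. Raschel, *On the functions counting walks with small steps in the quarter plane*, Publ. Math. IHÉS 116 (2012).
- [Li] L. Lipshitz, *D-finite power series*, J. Algebra 122 (1989).
- [OSR] T. F. O'Malley, L. Spruch, L. Rosenberg, *Modification of effective-range theory in the presence of a long-range $(r^{-4})$ potential*, J. Math. Phys. 2 (1961).
- [RT] J. Ratzkin, A. Treibergs, *A capture problem in Brownian motion and eigenvalues of spherical domains*, arXiv:math/0505274.
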